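\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title{Inelasticity of Soliton Collisions\\ for the NLS in $\mathbb R^{1+3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We study the collision of two solitons for the focussing cubic Schr\"odinger equation in $\R^3$ and, more generally, for
\be\label{NLS}
iu_t+\Delta u+f(|u|^2)u=0,\qquad f(0)=0,\quad f'(0)\ne0 .
\ee
Suppose that a solution approaches a sum of two ground state solitons with different velocities, at an exponential rate, as $t\to-\infty$. We prove that it cannot approach a sum of two solitons as $t\to+\infty$, nor a sum of one or three. The masses, velocities, phases and impact parameter are arbitrary, and no rate is assumed at $+\infty$.

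The proof is not perturbative. An elastic collision would force the scattering amplitude of the linearized Hamiltonian to vanish at a certain complex energy, for an open set of directions. We show that this never happens.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Throughout, $f$ is real and smooth on $[0,\infty)$, $f(0)=0$, $f'(0)\neq0$, and $N(z)=f(|z|^2)z$ has bounded third derivatives as a map of $\R^2$. The cubic nonlinearity $f(s)=s$ and the saturable one $f(s)=s/(1+s)$ are examples. Solutions are continuous in time with values in $H^1(\R^3)$.

A \emph{ground state} is a positive radial $H^1$ solution of $-\Delta Q+\kappa^2Q=N(Q)$, $\kappa>0$, for which $-\Delta+\kappa^2-f(Q^2)-2f'(Q^2)Q^2$ has at most one negative eigenvalue. In the cubic case these are the usual ground states. Each one generates the \emph{solitons}
\[
R(t,x)=e^{i(v\cdot x/2-|v|^2t/4+\kappa^2t+\Gamma)}Q(x-vt-y).
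\]
A solution $u$ is an \emph{incoming two-soliton} if there are solitons $R_1$, $R_2$ with velocities $v_1\ne v_2$, and $\beta_0>0$, such that
\be\label{in}
\|u(t)-R_1(t)-R_2(t)\|_{H^1}=O(e^{\beta_0t})\quad\text{as }t\to-\infty .
\ee
We label the solitons so that $\kappa_1\le\kappa_2$. For the cubic equation, incoming two-solitons exist for every choice of $R_1$, $R_2$ with $v_1\neq v_2$ \cite{CMM}. For stable ground states see \cite{MM0}.

\begin{theorem}[Main result]\label{main}
Let $u$ be an incoming two-soliton for \eqref{NLS} that exists for all time. Then $u$ has no decomposition
\be\label{out}
u(t,x)=\sum_{l=1}^K\phi_l(t,x-x_l(t))+o_{H^1}(1),\qquad t\to+\infty,
\ee
in which $K\le3$, the profiles $\phi_l(t)$ stay in a compact subset of $H^1$, and the limits $w_l=\lim x_l(t)/t$ exist. The same is true for any $K$ if the $w_l$ lie in a plane.

In particular, the collision is never elastic.
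\end{theorem}

The outgoing objects in \eqref{out} may be ground states, excited states, breathers, or clusters that separate slowly.

\subsection{Background}
For the cubic equation, Schlag \cite{Sch} and Beceanu \cite{Bec} constructed a codimension-one manifold of solutions that converge to one soliton plus radiation. Their spectral assumption has since been proved by Li and Yang; see Kim \cite{Kim} for references and for all powers. Nakanishi and Schlag \cite{NS} showed, for radial data near the ground state energy, that this manifold separates scattering from blow-up.

Far from one soliton, the expected picture is that of the soliton resolution conjecture; see \cite{Tao,HJW}. A basic question within that picture is whether solitons can interact without radiating. They can for the cubic equation on the line, which is integrable \cite{ZS}. For non-integrable equations it is expected that they cannot. For the radial energy-critical wave equation, a statement of this kind is a main step in the proof of soliton resolution \cite{DKM}.

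\subsection{Known results on collisions}
Martel and Merle proved inelasticity for the quartic gKdV equation when one soliton is small \cite{MM1}, when the two are nearly equal \cite{MM2}, and in an explicit range of speeds \cite{MM3}. In \cite{MM4} they proved it for the energy-critical wave equation in dimension five, whose solitons have polynomial tails. The papers \cite{MM3,MM4} are the closest to ours. In both, the interaction of distant solitons leaves a spatial tail that is incompatible with a pure multi-soliton at the other end of time.

For Schr\"odinger equations, collisions have been described in perturbative regimes, such as high speed \cite{AFS} or one small soliton on the line \cite{Per}. We know of no earlier proof of inelasticity for \eqref{NLS} that is valid for all parameters.

\subsection{Current paper}
Theorem \ref{main} follows from a lower bound on the spread of the outgoing velocities.

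\begin{theorem}\label{spread}
Let $u$ be a global incoming two-soliton with $\sup_t\|u(t)\|_{H^1}<\infty$. Let $\mc C\subset\R^3$ be a compact convex set such that, for every $\delta>0$,
\be\label{conf}
\int_{\operatorname{dist}(x/t,\mc C)>\delta}|u(t,x)|^2dx\to0\quad\text{as }t\to+\infty .
\ee
Then for every unit vector $\theta$ with $\theta\cdot(v_1-v_2)\ge0$,
\[
\max_{w\in\mc C}\theta\cdot(w-v_2)\ge|v_1-v_2| .
\]
\end{theorem}

Here is the mechanism. Long before the collision, the tail of $R_1$ looks, near $R_2$, like a plane wave of complex momentum, and $R_2$ scatters it. The scattered wave produces a logarithmic singularity in the space-time Fourier transform of the nonlinearity, on the complexified paraboloid. If no mass travels fast enough in the direction $\theta$, that transform vanishes along a path leading to the singularity. The scattering amplitude in the direction $\theta$ must then be zero. On the line this is possible, because there are reflectionless potentials. In $\R^3$ we show that it is not.

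The principle that nontrivial scattering in several dimensions forces production goes back to Aks \cite{Aks} and to Zakharov and Schulman \cite{ZSc}. Our continuation in the scattering angle is modelled on Lehmann's \cite{Leh}.

We do not remove the exponential rate in \eqref{in}, and we obtain no lower bound on the amount of radiation. We also do not exclude the production, without radiation, of four or more solitons with non-coplanar velocities.

\subsection{Linear estimates}
Let $Q$ be a ground state. The radial equation gives
\be\label{tail}
Q(x)=C_Q|x|^{-1}e^{-\kappa|x|}\big(1+O(|x|^{-1})\big),\quad C_Q>0,\qquad |\nabla Q|\les e^{-\kappa|x|}.
\ee
Put $\omega=\kappa^2$, $a=f(Q^2)+f'(Q^2)Q^2$ and $b=f'(Q^2)Q^2$. In the frame of the soliton, the linearized equation is
\[
w_t=\mc Aw,\qquad \mc A=-i\mc L,\qquad \mc Lw=(-\Delta+\omega-a)w-b\bar w .
\]
These operators are real-linear, and we use the inner product $\langle g,h\rangle=\re\int g\bar h$. In the variables $(w,\bar w)$ the spectral problem is governed by
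\[
M(\lambda)=-\Delta+\omega-V-\lambda J,\qquad V=\begin{pmatrix}a&b\\b&a\end{pmatrix},\quad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Let $k=c/2+i\kappa_0$ with $c>0$ and $0<\kappa_0\le\kappa$. Then $k^2+\omega$ has positive real and imaginary parts, so $M(k^2+\omega)$ is invertible by Lemma \ref{spec}. Put $\mathsf e_\xi=(e^{i\xi\cdot x},0)$ and define the scattering amplitude
\be\label{amp}
T(\xi,\xi')=\int\big(\mathsf e_{-\xi}+M(k^2+\omega)^{-1}V\mathsf e_{-\xi}\big)\cdot V\mathsf e_{\xi'}\,dx ,
\ee
where the dot is bilinear. It is holomorphic where $|\im\xi|$, $|\im\xi'|$ and $|\im(\xi-\xi')|$ are less than $2\kappa$.

\begin{proposition}\label{nonzero}
Fix a unit vector $\theta_0$. The set of unit vectors $\theta$ with $\theta\cdot\theta_0>0$ and $T(k\theta,k\theta_0)=0$ has empty interior in the sphere.
\end{proposition}

This proposition and the other linear results are proved in Section \ref{linear}, which does not depend on Section \ref{nonlinear}. The letter $\delta$ denotes positive constants that may change from line to line.

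\section{Proof of the Nonlinear Results}\label{nonlinear}
\subsection{Formulation of the problem}
Let $u$ be a global incoming two-soliton that is bounded in $H^1$. Since $\|N(u)\|_{W^{1,6/5}}\les\|u\|_{H^1}^3$, the endpoint Strichartz estimate \cite{KT} gives
\be\label{str}
\sup_n\|u\|_{L^2([n,n+1];W^{1,6})}<\infty .
\ee
By the symmetries of the equation we may assume that $R_2=e^{i\omega t}Q_2(x)$, $\omega=\kappa_2^2$. In this section
\[
v=v_1,\quad c=|v|,\quad \hat v=v/c,\quad \kappa=\kappa_1,\quad \gamma=c\kappa,\quad k=c/2+i\kappa,
\]
and $V$, $M$, $T$ are those of $Q_2$. Put $r_1=e^{-\kappa|x-vt|}$ and $r_2=e^{-\kappa|x|}$. Then $|R_j|+|\nabla R_j|\les r_j$, and
\be\label{overlap}
\|r_1r_2\|_{L^1\cap L^\infty}\les_\beta e^{\beta t}\qquad(t\le0,\ \beta<\gamma).
\ee
Let $\mc V_jw=N'(R_j)w$, where $N'$ is the real differential.

\subsection{The incoming solitons}
An unstable soliton may carry a growing mode that is larger than the interaction. We absorb this mode into the soliton, as in \cite{DR,Com}.

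\begin{lemma}\label{corr}
There are $\mu>0$ and functions $U_1,U_2$, bounded in $H^2$ and equal to $R_1,R_2$ for $t\ge0$, with the following properties. Put
\[
E_j=(i\partial_t+\Delta)U_j+N(U_j),\qquad \ep=u-U_1-U_2 .
\]
Then for $t\le0$ and every $\beta<\gamma$,
\[
|U_j-R_j|\les e^{\mu t}r_j,\quad |E_j|\les e^{2\gamma t}r_j^{1+\mu},\quad \|\ep\|_\infty\les e^{\mu t},\quad \|\ep\|_2\les_\beta e^{\beta t}.
\]
\end{lemma}

\begin{proof}
Let $\sigma_j$, $Y_j$ and $\alpha_j$ be the unstable eigenvalue, eigenfunction and coordinate attached to $R_j$ in Section \ref{specsec}. If there is no such eigenvalue, take $U_j=R_j$ and $\alpha_j=0$. Fix a small $\mu<\min(\beta_0,\gamma/2,\sigma_1,\sigma_2)$.

The function $D_0=N(u)-N(R_1)-N(R_2)$ obeys $\|D_0\|_2+\|\nabla D_0\|_1\les e^{\mu t}$. Bernstein's inequality and the dispersive estimate bound the piece of $e^{i\tau\Delta}D_0(t)$ at frequency $2^n$, in $L^\infty$, by $e^{\mu t}\min(2^{3n/2},2^{-n}\tau^{-3/2})$. The integral of this in $\tau>0$ is $O(2^{-n/6}e^{\mu t})$. Duhamel's formula from $-\infty$ therefore gives $\|u-R_1-R_2\|_\infty\les e^{\mu t}$.

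Given $A_j\in\R$, define $U_j$, in the frame of $R_j$, to be
\[
Q_j+\chi(t)\sum_{n=1}^{n_0}A_j^ne^{n\sigma_jt}Z_n,\qquad Z_1=Y_j .
\]
Here $\chi$ is smooth, $\chi=1$ for $t\le-1$, $\chi=0$ for $t\ge0$, and $n_0\sigma_j>2\gamma$. For $n\ge2$, cancelling the term of order $e^{n\sigma_jt}$ in the equation amounts to solving $(\mc A_j-n\sigma_j)Z_n=h_n$, where $h_n$ is at least quadratic in $Z_1,\dots,Z_{n-1}$. By Lemma \ref{spec} this can be done, and $Z_n$ and $\Delta Z_n$ are $O(e^{-\kappa'|x|})$ for some $\kappa'>\kappa_j$. For every $A_1,A_2$, Taylor's formula now gives the first three bounds, as well as $\|\ep\|_2\les e^{\mu t}$.

It remains to choose $A_1,A_2$. We have $(i\partial_t+\Delta+\mc V_1+\mc V_2)\ep=S$, with
\[
|S|\les r_1r_2+e^{\mu t}|\ep|+|E_1|+|E_2| .
\]
Suppose that $\|\ep\|_2\les e^{\beta t}$ with $\mu\le\beta<\gamma$. Take $\beta<\beta'<\min(\beta+\mu,\gamma)$, with $\beta'\ne\sigma_1,\sigma_2$. Then $\|S\|_2\les e^{\beta't}$, and \eqref{ode} gives
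\[
\alpha_j(\ep)=B_je^{\sigma_jt}+O(e^{\beta't}),
\]
where we may take $B_j=0$ unless $\beta\le\sigma_j<\beta'$.

Replace $A_j$ by $A_j+B_j$. If $B_j\neq0$, this changes $\ep$ by $-B_je^{\sigma_jt}Y_j+O_{L^2}(e^{2\sigma_jt})$ in the frame of $R_j$. We have $2\sigma_j>\beta'$, and by \eqref{overlap} the effect on the other coordinate is $O(e^{(\sigma_j+\mu)t})$. So the new $\ep$ satisfies the previous bounds, and also $\alpha_j(\ep)=O(e^{\beta't})$ for $j=1,2$. Lemma \ref{two} gives $\|\ep\|_2\les e^{\beta't}$. Iterating, we reach every $\beta<\gamma$, and each $A_j$ changes at most once.
\end{proof}

For all $t\in\R$ we have
\be\label{eq}
(i\partial_t+\Delta)\ep=-D,\qquad D=N(u)-N(U_1)-N(U_2)+E_1+E_2 .
\ee
Put $d=(r_1+r_2)|\ep|+r_1r_2+1_{t\le0}\,e^{2\gamma t}(r_1^\mu+r_2^\mu)$. Then
\be\label{D}
|D|\les|\ep|^3+(r_1+r_2)d,\qquad \|d(t)\|_{L^1\cap L^2}\les_\beta\min(1,e^{\beta t})\quad(0<\beta<\gamma).
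\ee
In particular $D$ is bounded in $L^1\cap L^2$.

\subsection{Exponential decay ahead of the outgoing mass}
The next three subsections prove the following statement.

\begin{proposition}\label{key}
Let $\theta$ be a unit vector and $0<\theta\cdot v<c_0<c$. If $\|u(t)\|_{L^2(\theta\cdot x>c_0t)}\to0$ as $t\to+\infty$, then $T(k\theta,k\hat v)=0$.
\end{proposition}

Assume its hypotheses. Choose coordinates with $\theta\cdot x=x_1$, and put $\nu=\theta\cdot v$. Fix $c_1\in(c_0,c)$, and let
\[
I=(c_1,3c/2),\qquad W_{\eta,s}(t,x)=e^{\eta(x_1-st)} .
\]

\begin{lemma}\label{first}
There is $\eta_0>0$ such that $W_{\eta,s}\ep\in L^\infty_tL^4_x$ for $0<\eta<\eta_0$ and $s\in I$.
\end{lemma}

\begin{proof}
In this proof we pass to the Galilean frame that moves with velocity $c_0\theta$. In that frame $\|\ep(t)\|_{L^2(x_1>0)}\to0$ as $t\to+\infty$, and the solitons have $x_1$-velocities in $[-c_0,0)$.

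A free wave with frequencies in $\{\xi_1>0\}$ concentrates in $\{x_1>0\}$ as $t\to+\infty$. So for each $p>0$, the part of $e^{-it\Delta}\ep(t)$ with $\xi_1>p$ tends weakly to zero. We apply Duhamel's formula from $+\infty$ to the frequencies $\xi_1>p$, and from $-\infty$ to the others. With $K_p$ as in Lemma \ref{kernel}, this gives
\be\label{rep}
\ep(t)=\int_\R K_p(t-t')D(t')\,dt',
\ee
the integral converging absolutely in $L^2+L^\infty$. The same formula holds for any average of the $K_p$ over $p>0$.

For $L\ge1$ define
\begin{gather*}
\Omega_L=\{t\le-L\}\cup\big\{t>-L,\ x_1>\sqrt{L(t+L)}\big\},\\
m(L)=\sup_t\|1_{\Omega_L}\ep(t)\|_{L^{24/7}\cap L^4}.
\end{gather*}
Then $m(L)\to0$ as $L\to\infty$. This follows from the decay of $\ep$ at $-\infty$, the hypothesis at $+\infty$, compactness on bounded time intervals, and the bound in $H^1$.

If $t\ge-\delta L$ with $\delta$ small, $\Omega_L$ is at distance at least $L/4$ from both solitons. If $t\le-\delta L$, then $d$ is exponentially small in $L$. Hence \eqref{D} gives
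\be\label{src}
\sup_t\|1_{\Omega_L}D(t)\|_{L^{8/7}\cap L^{4/3}}\les m(L)^3+e^{-\delta L}.
\ee
We claim that, with $L'=0.81L$ and $L$ large,
\be\label{rec}
m(L)\les m(L')^{5/3}+e^{-\delta L}.
\ee
Times $t\le-L$ contribute $O(e^{-\delta L})$. Fix $t>-L$, and put $X=\sqrt{L(t+L)}$ and $h=L/X$. Use \eqref{rep} with the average $K$ that Lemma \ref{kernel} provides for these $h$ and $L$, and split the source according to $\Omega_{L'}$.

Consider first the part inside $\Omega_{L'}$. Use the $L^{4/3}\to L^4$ bound for $|t-t'|\le1$ and the $L^{8/7}\to L^8$ bound otherwise. The time factors $|t-t'|^{-3/4}$ and $|t-t'|^{-9/8}$ are integrable on these ranges. By \eqref{src} the contribution is $g_1+g_2$, with $\|g_1\|_4+\|g_2\|_8\les m(L')^3+e^{-\delta L}$.

Now let $(t',z)\notin\Omega_{L'}$ and $\tau=t-t'$. Then $\tau<t+L=X/h$, and by concavity
\[
z_1\le0.9\sqrt{L(t'+L)}\le0.9(X-h\tau/2).
\]
So for $x_1>X$ and $0.45h\le2p\le0.5h$,
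\[
x_1-z_1-2p\tau\ge0.1X-(2p-0.45h)\tau\ge X/20=L/(20h).
\]
Lemma \ref{kernel} gives $|K(\tau,x-z)|\les e^{-\delta L}|\tau|^{-3/2}$. We use this for $|\tau|\ge e^{-\delta L}$, and the $L^2$ bound for smaller $|\tau|$. On $\{x_1>X\}$ the contribution is $g_3+g_4$, with $\|g_3\|_2+\|g_4\|_\infty\les e^{-\delta L/2}$.

At each point of $\{x_1>X\}$ we have $|\ep|\le4|g_i|$ for some $i$. On each of these four sets, interpolate with the bound for $\ep$ in $L^2\cap L^6$. For $g_1$ and $g_2$ the worst exponent is $5/9$, which arises when $L^{24/7}$ is placed between $L^2$ and $L^8$. For $g_3$ and $g_4$ the exponents are positive. This proves \eqref{rec}.

Since $0.81\cdot\frac53>1$ and $m(L)\to0$, \eqref{rec} implies exponential decay. Indeed, let $C$ and $\delta$ be the constants in \eqref{rec}. Choose $\epsilon$ with $C\epsilon^{2/3}\le\frac12$. Then choose $L_0$ such that $m\le\epsilon/2$ on $[0.81L_0,\infty)$ and $Ce^{-\delta L_0/2}\le\epsilon/2$. Finally choose $\delta'\le\delta/2$ with $e^{-\delta'L_0}\ge\frac12$. The bound $m(L)\le\epsilon e^{-\delta'L}$ holds on $[0.81L_0,L_0]$, and \eqref{rec} propagates it to all larger $L$.

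For $s'=s-c_0>0$ we have $\sqrt{L(t+L)}\le s't+L(s'+1/(4s'))$. Thus $\{x_1-s't>\ell\}\subset\Omega_{\delta\ell}$, with $\delta$ uniform in $s\in I$. The lemma follows.
\end{proof}

\subsection{Improving the rate}
We return to the frame of $R_2$. The weight $W_{\eta,s}e^{\delta(|t|+|x_1|)}$ is bounded by a sum of four weights $W$ with parameters near $(\eta,s)$. So a weighted bound that holds on an open set of parameters holds locally uniformly there, and with this extra factor.

For $0<\eta\le\kappa$ we have
\be\label{rw}
e^{\eta x_1}r_1\le e^{\eta\nu t},\qquad e^{\eta x_1}r_2\le1 .
\ee
Since $0<\nu<s$ for $s\in I$, \eqref{D} gives
\be\label{loc}
W_{\eta,s}(r_1+r_2)d\in L^1_t(L^1\cap L^2)_x\qquad\text{if }0<\eta\le\kappa,\ s\in I,\ \eta s<\gamma .
\ee

\begin{lemma}\label{second}
We have $W_{\eta,s}\ep\in L^\infty_tL^2_x$ for $0<\eta<2\kappa/3$ and $s\in I$. Moreover, for $\zeta=c/2+i\eta$ with $0<\eta<\kappa$,
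\be\label{F}
F(\zeta):=\iint_{\R^{1+3}}D(t,x)\,e^{-i\zeta x_1+i\zeta^2t}\,dx\,dt=0 .
\ee
\end{lemma}

\begin{proof}
Suppose that $W_{\eta,s}\ep\in L^\infty_tL^q_x$ for $0<\eta<\eta_*$ and $s\in I$, where $q=2$ or $q=4$. On a slab $\{n\le x_1\le n+1\}$ we have the Gagliardo--Nirenberg inequalities
\[
\|\ep\|_6\les\|\ep\|_2^{1/2}\|\ep\|_{W^{1,6}}^{1/2},\qquad \|\ep\|_6\les\|\ep\|_4^{4/5}\|\ep\|_{W^{1,6}}^{1/5}.
\]
By \eqref{str}, on the product of such a slab with a unit time interval,
\[
\||\ep|^3\|_{L^1_tL^2_x}\les\|\ep\|_{L^\infty_tL^q_x}^{3/2}.
\]
Summing, we get $W_{\eta,s}|\ep|^3\in L^1_tL^2_x$ for $\eta<3\eta_*/2$. With \eqref{loc}, this shows that $W_{\eta,s}D\in L^1_tL^2_x$ for $\eta<\min(3\eta_*/2,2\kappa/3)$. Lemma \ref{PW} then gives $W_{\eta,s}\ep\in L^\infty_tL^2_x$ in the same range. Starting from Lemma \ref{first}, finitely many steps prove the first claim.

Next, $W_{\eta,s}|\ep|^3=|\ep|\,|W_{\eta/2,s}\ep|^2$. By \eqref{str}, $\ep$ is bounded in $L^1_tL^\infty_x$ on unit time intervals. Hence
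\be\label{cubic}
W_{\eta,s}|\ep|^3\in L^1_{t,x},\quad\text{locally uniformly for }0<\eta<4\kappa/3,\ s\in I .
\ee
The exponential in \eqref{F} has modulus $W_{\im\zeta,2\re\zeta}$. So $F$ is holomorphic on the connected open set
\[
\{0<\im\zeta<\kappa,\ \ 2\re\zeta\in I,\ \ \im\zeta^2<\gamma\}.
\]
By Lemma \ref{PW} it vanishes where $\im\zeta<2\kappa/3$, and therefore everywhere on this set.
\end{proof}

\subsection{The logarithmic singularity}
\begin{proof}[Proof of Proposition \ref{key}]
Let $\zeta=c/2+i\eta$ with $\kappa/2\le\eta<\kappa$, and put $\lambda=\zeta^2+\omega$. We let $\eta\uparrow\kappa$, and $O(1)$ refers to this limit. By \eqref{D}, \eqref{rw} and \eqref{cubic}, the part of \eqref{F} with $t>0$ is $O(1)$.

For a function $w(t,x)$ put
\[
\vec w=(e^{-i\omega t}w,\ e^{i\omega t}\bar w),\qquad \tilde w=\int_{-\infty}^0e^{i\lambda t}\vec w(t)\,dt .
\]
Then $\overrightarrow{\mc V_2w}=V\vec w$. Since $|e^{i\lambda t}|=e^{-c\eta t}$ and $c\eta<\gamma$, the integrals $\tilde\ep$ and $\tilde D$ converge in $L^2$. Write
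\[
D=\mc V_2\ep+\mc V_2R_1+D_1 .
\]
Equation \eqref{eq} reads $(iJ\partial_t+\Delta-\omega)\vec\ep=-\vec D$, and it transforms into
\[
M(\lambda)\tilde\ep=V\tilde R_1+\tilde D_1+iJ\vec\ep(0).
\]
We have $\re\lambda\ge c^2/4$ and $\im\lambda\geq\gamma/2$, so $M(\lambda)$ is invertible, up to and including $\eta=\kappa$. Put
\[
\Psi_0=\mathsf e_{-\zeta\theta},\qquad \Psi_1=M(\lambda)^{-1}V\Psi_0,\qquad \Psi=\Psi_0+\Psi_1 .
\]
Since $|V\Psi_0|\les e^{-\kappa|x|}$, Lemma \ref{spec} gives $|\Psi_1|\les e^{-\delta_0|x|}$, uniformly in $\eta$, for some $0<\delta_0<\kappa/2$.

The part of \eqref{F} with $t<0$ is $\int\Psi_0\cdot(V\tilde\ep+V\tilde R_1+\tilde D_1)\,dx$. As $M(\lambda)$ is symmetric for the bilinear pairing, we obtain
\be\label{id}
0=F(\zeta)=\int\Psi\cdot V\tilde R_1\,dx+\int\Psi\cdot\tilde D_1\,dx+O(1).
\ee

\emph{The remainder.} Because the third derivatives of $N$ are bounded,
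\[
|N(z+w)-N(z)-N'(z)w-N(w)|\les|z||w|^2 .
\]
Apply this with $z=U_2$ and $w=U_1+\ep$. With Lemma \ref{corr}, it gives for $t\le0$
\[
|D_1|\les|\ep|^3+r_1d+r_2\big(|\ep|^2+e^{\mu t}d\big)+|E_1|+|E_2| .
\]
Let $\delta_0\le\eta'\le\kappa$, and take $\beta$ close to $\gamma$ in \eqref{D}. By \eqref{rw}, every term except the first, multiplied by $e^{\eta'x_1}$, is $O(e^{(\gamma+\delta)t})$ in $L^1_x$. For the term $r_1d$ this uses $\nu>0$. Since $|\Psi|\les e^{\eta x_1}+e^{\delta_0x_1}$, these terms contribute $O(1)$ to \eqref{id}. The cubic term is controlled by \eqref{cubic} when paired with $\Psi_0$, and by $\|\ep\|_3^3\les e^{2\beta t}$ when paired with $\Psi_1$. Thus $\int\Psi\cdot\tilde D_1\,dx=O(1)$.

\emph{The main term.} Put $P(t,x)=e^{ik\hat v\cdot x-ik^2t}$. There is a constant $C_1\ne0$ such that, for all $x$ and $t\le-1$,
\[
\big|R_1-C_1|t|^{-1}P\big|\les t^{-2}\langle x\rangle^4|P| .
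\]
When $\langle x\rangle^2\le\delta|t|$, this follows from \eqref{tail} by expanding the distance to the centre of $R_1$. Otherwise it follows from $|R_1|\les|P|$.

Since $\theta\cdot\hat v>0$, we have $|\eta\theta-\kappa\hat v|\le\sqrt2\kappa$. Hence $|\Psi||V||P|\les e^{\gamma t}e^{-\delta|x|}$, and
\begin{align*}
\int\Psi\cdot V\tilde R_1\,dx={}&C_1T_\eta\int_{-\infty}^{-1}e^{i(\zeta^2-k^2)t}\frac{dt}{|t|}\\
&+T'_\eta\int_{-\infty}^{-1}e^{i(\zeta^2+\bar k^2+2\omega)t}\frac{dt}{|t|}+O(1).
\end{align*}
Here $T'_\eta=O(1)$, and $T_\eta=\int\Psi\cdot V\mathsf e_{k\hat v}\,dx$ tends to $T(k\theta,k\hat v)$.

In the second integral the exponential is bounded and its frequency has real part at least $c^2/2$, so that integral is $O(1)$. In the first, $i(\zeta^2-k^2)=(\kappa-\eta)(c+i(\kappa+\eta))$, so that integral equals $-\log(\kappa-\eta)+O(1)$. Dividing \eqref{id} by $\log(\kappa-\eta)$ and letting $\eta\uparrow\kappa$, we find $T(k\theta,k\hat v)=0$.
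\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{spread}]
We keep the normalization $v_2=0$. If the conclusion fails, then by continuity there is a nonempty open set of unit vectors $\theta$ with
\[
0<\theta\cdot v<c,\qquad \max_{w\in\mc C}\theta\cdot w<c .
\]
For each of them, \eqref{conf} gives the hypothesis of Proposition \ref{key} with some $c_0<c$. So $T(k\theta,k\hat v)=0$ on this open set, which contradicts Proposition \ref{nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{out} holds with coplanar $w_l$, as is automatic when $K\le3$. Then $u$ is bounded in $H^1$, and \eqref{conf} holds with $\mc C$ the convex hull of the $w_l$.

Let $m_j=\|Q_j\|_2^2$. By \eqref{in}, the conserved mass is $m_1+m_2$, and the conserved momentum is $\Pi=2\im\int\bar u\nabla u=m_1v_1+m_2v_2$. Take $\varphi\in C_c^\infty(\R^3;\R^3)$ with $\varphi(x)=x$ on a large ball centred at $0$. By \eqref{conf}, uniformly for $0\le t\le\tau$,
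\[
\frac d{dt}\int\tau\varphi(x/\tau)|u|^2dx=\Pi+o(1)\quad\text{as }\tau\to\infty .
\]
Hence $\int\varphi(x/\tau)|u(\tau)|^2dx\to\Pi$, and so $\Pi/(m_1+m_2)\in\mc C$.

Let $\theta$ be a unit normal to a plane containing $\mc C$, oriented so that $\theta\cdot(v_1-v_2)\ge0$. For every $w\in\mc C$,
\[
\theta\cdot(w-v_2)=\frac{m_1}{m_1+m_2}\,\theta\cdot(v_1-v_2)<|v_1-v_2| .
\]
This contradicts Theorem \ref{spread}.
\end{proof}

\section{Linear Estimates}\label{linear}
\subsection{Spectrum of the Hamiltonian}\label{specsec}
The following facts are classical for the cubic equation; see \cite{Sch}. We include a proof to show that no spectral assumption is needed. Let $Q$ be a ground state, with $\kappa$ and $\omega$ as in \eqref{tail}. Let $\mc E$ be the real vector space of $L^2$ solutions of $w_t=\mc Aw$ that decay exponentially as $t\to-\infty$.

\begin{lemma}\label{spec}
\begin{enumerate}
\item Either $\mc E=\{0\}$, or $\mc E$ is spanned by $e^{\sigma t}Y$ with $\sigma>0$. In the second case there is a real multiple $Y^*$ of $i\bar Y$ with $\mc A^*Y^*=\sigma Y^*$ and $\langle Y,Y^*\rangle=1$.
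\item $M(\lambda):H^2\to L^2$ is invertible if $\im\lambda>0$ and $\lambda\ne i\sigma$.
\item Let $\im\lambda>0$, $\phi\in H^2$, and $0<\kappa'<\min(2\kappa,\re\sqrt{\omega\pm\lambda})$. If $|M(\lambda)\phi|\le Ce^{-\kappa'|x|}$, then $|\phi|\les(C+\|\phi\|_{H^2})e^{-\kappa'|x|}$, locally uniformly in $\lambda$. For $\lambda=in\sigma$, $n\ge1$, one can take $\kappa'>\kappa$ independent of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
On imaginary functions $\mc L$ acts as $-\Delta+\omega-f(Q^2)$, which is nonnegative because $Q>0$. So $\mc L$ has at most one negative eigenvalue.

Suppose that $\dim\mc E\ge2$. Mollifying in time gives two independent elements that decay in $H^2$. Some nonzero combination $w$ has $w(0)$ in the nonnegative spectral subspace of $\mc L$. The conserved quantity $\langle\mc Lw,w\rangle$ is zero, so $\mc Lw(0)=0$. Then $w$ is constant in time, hence zero, a contradiction. Thus $\dim\mc E\le1$, and translation invariance gives the form $e^{\sigma t}Y$.

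The operator $M(\lambda)+V$ is invertible for $\im\lambda>0$, and $V$ is relatively compact. So $M(\lambda)$ is Fredholm of index zero. An element $\phi$ of its kernel gives the element $e^{-i\lambda t}\phi$ of the complexification of $\mc E$. This proves (2).

From $\mc A\bar Y=-\sigma\bar Y$ we get $\mc A^*(i\bar Y)=\sigma i\bar Y$. If $\langle Y,i\bar Y\rangle=0$, the Fredholm alternative would give a generalized eigenvector, hence a second element of $\mc E$. This completes (1).

For (3), write $\phi=(M(\lambda)+V)^{-1}(M(\lambda)\phi+V\phi)$. The inverse has kernels $e^{-\sqrt{\omega\mp\lambda}|x|}/(4\pi|x|)$, and $|V\phi|\les\|\phi\|_\infty e^{-2\kappa|x|}$. Finally, $\re\sqrt{\omega\pm in\sigma}\ge\re\sqrt{\omega+i\sigma}>\kappa$.
\end{proof}

Now consider two solitons as in Section \ref{nonlinear}. Write $R_j=e^{i\Theta_j}Q_j(x-v_jt-y_j)$. A function $w$, seen \emph{in the frame of} $R_j$, is $w^{(j)}(t,x)=(e^{-i\Theta_j}w)(t,x+v_jt+y_j)$. Put $\alpha_j(w)=\langle w^{(j)},Y_j^*\rangle$, or $\alpha_j=0$ if $\mc E_j=\{0\}$. If
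\be\label{lin}
(i\partial_t+\Delta+\mc V_1+\mc V_2)w=S,
\ee
then the decay of $Y_j^*$ gives, for $t\le0$,
\be\label{ode}
|\dot\alpha_j-\sigma_j\alpha_j|\les\|S\|_2+e^{\gamma t}\|w\|_2 .
\ee

\begin{lemma}\label{two}
Let $0<\beta<\beta'$, and let $w\in C((-\infty,0];L^2)$ solve \eqref{lin}. If $\|w\|_2\les e^{\beta t}$ and $\|S\|_2+|\alpha_1(w)|+|\alpha_2(w)|\les e^{\beta't}$, then $\|w\|_2\les e^{\beta't}$.
\end{lemma}

\begin{proof}
If not, there are $t_n\to-\infty$ with $e^{-\beta't_n}\|w(t_n)\|_2\to\infty$. Choose $t'_n\le t_n$ at which $e^{-\beta t}\|w(t)\|_2$ is at least half its supremum over $t\le t_n$. Then also $e^{-\beta't'_n}\|w(t'_n)\|_2\to\infty$. Put $w_n(t)=w(t'_n+t)/\|w(t'_n)\|_2$. For $t\le0$ we have $\|w_n(t)\|_2\le2e^{\beta t}$, while the source and the coordinates $\alpha_j$ of $w_n$ are $o(1)e^{\beta't}$.

Pass to the frame of $R_j$. By local smoothing \cite{CS}, the sequence is bounded in $L^2_{t,\rm loc}H^{1/2}_{x,\rm loc}$. By the equation and the Aubin--Lions lemma, a subsequence converges in $L^2_{\rm loc}(dt\,dx)$. The other soliton recedes to infinity, so the limit belongs to $\mc E_j$. It is orthogonal to $Y_j^*$, so it is zero by Lemma \ref{spec}.

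The potentials decay in space, so it follows that the $L^1((-\infty,0];L^2)$ norm of $\mc V_j(t'_n+\cdot)w_n$ tends to zero, for $j=1,2$. Duhamel's formula from $-\infty$ now gives $\|w_n(0)\|_2\to0$, whereas $\|w_n(0)\|_2=1$.
\end{proof}

\subsection{The scattering amplitude}
\begin{proof}[Proof of Proposition \ref{nonzero}]
Since $V$ is radial, $T$ is invariant under simultaneous rotations of $\xi$ and $\xi'$. Put
\[
g(q)=T\Big(\big(\sqrt{k^2-q^2},q,0\big),\ \big(\sqrt{k^2-q^2},-q,0\big)\Big),
\]
with the branch of the root that equals $k$ at $q=0$. If $\theta$ and $\theta_0$ form the angle $2\vartheta<\pi/2$, then $T(k\theta,k\theta_0)=g(k\sin\vartheta)$. The function $g$ is holomorphic near the segment $\{k\sin\vartheta:0\le\vartheta<\pi/4\}$.

Next let $q=is$, $0\le s<\kappa$. The number $\im\sqrt{k^2+s^2}$ is positive and decreasing in $s$, so it is at most $\kappa_0$. Hence $|\im\xi|=|\im\xi'|\le\sqrt2\kappa$ and $|\im(\xi-\xi')|=2s<2\kappa$. So $g$ continues holomorphically along this segment too.

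If the proposition were false, we would have $g(is)=0$ for $0\le s<\kappa$. But $V\mathsf e_{-\xi}$ and $V\mathsf e_{\xi'}$ stay bounded in $L^2$ as $s\uparrow\kappa$, so
\[
g(is)=\int a(x)e^{2sx_2}dx+O(1)=4\pi\int_0^\infty a(r)\frac{\sinh2sr}{2sr}\,r^2dr+O(1).
\]
By \eqref{tail}, $a(r)\sim2f'(0)C_Q^2r^{-2}e^{-2\kappa r}$ as $r\to\infty$. Since $f'(0)\ne0$, the last integral diverges logarithmically as $s\uparrow\kappa$. This is a contradiction.
\end{proof}

\subsection{Other linear estimates}
The last two lemmas concern the free equation. Both treat some frequencies from the past and the others from the future, as in the Carleman estimate of Kenig, Ponce and Vega \cite{KPV}.

For $p\in\R$, let $K_p(\tau)$ be the Fourier multiplier with symbol $i1_{\xi_1<p}e^{-i\tau|\xi|^2}$ if $\tau>0$, and $-i1_{\xi_1>p}e^{-i\tau|\xi|^2}$ if $\tau<0$.

\begin{lemma}\label{kernel}
For $2\le q\le\infty$, uniformly in $p$,
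\[
\|K_p(\tau)\|_{L^{q'}\to L^q}\les|\tau|^{-3(1/2-1/q)}.
\]
Given $h>0$ and $L\ge1$, there is an average $K$ of the $K_p$ over $\Lambda=[9h/40,h/4]$ whose convolution kernel satisfies
\[
|K(\tau,x)|\les e^{-\delta L}|\tau|^{-3/2}\quad\text{whenever}\quad\min_{p\in\Lambda}(x_1-2p\tau)\ge\frac L{20h}.
\]
The constants are absolute.
\end{lemma}

\begin{proof}
The kernel of $K_p(\tau)$ is the free kernel in $(x_2,x_3)$, of size $C|\tau|^{-1}$, times a constant multiple of
\[
G(p)=\int e^{i(x_1\xi-\tau\xi^2)}d\xi .
\]
The integral is over $\xi<p$ if $\tau>0$, and over $\xi>p$ if $\tau<0$. Van der Corput's lemma gives $|G(p)|\les|\tau|^{-1/2}$. Interpolation with the $L^2$ bound proves the first claim.

The function $G$ is entire. Let $\im p\ge0$ and $\rho=x_1-2\tau\re p>0$. By Cauchy's theorem, $G(p)$ is the integral along the corresponding horizontal ray from $p$. Along that ray the modulus of the integrand is monotone and at most $e^{-\rho\im p}$. Van der Corput's lemma now gives $|G(p)|\les|\tau|^{-1/2}e^{-\rho\im p}$.

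Average over $\Lambda$ with density proportional to $\varphi(p)=e^{-L(p-p_0)^2/h^2}$, where $p_0$ is the midpoint. The half-length of $\Lambda$ is $h/80$, and $\int_\Lambda\varphi\gtrsim h/\sqrt L$. In $\int_\Lambda\varphi G\,dp$, replace $\Lambda$ by the other three sides of the rectangle of height $h/160$ above it. On the vertical sides $|\varphi|\le e^{-3L/160^2}$. On the top side $|\varphi|\le e^{L/160^2}$ and $e^{-\rho\im p}\le e^{-L/3200}$. So $|\varphi G|\les e^{-\delta L}|\tau|^{-1/2}$ on all three sides, and the second claim follows.
\end{proof}

\begin{lemma}\label{PW}
Let $I$ be a bounded open interval and $\eta_0,\eta_1>0$. Let $\ep\in C(\R;L^2)$ solve $(i\partial_t+\Delta)\ep=-D$. Assume that, for all $s\in I$,
\[
W_{\eta,s}\ep\in L^\infty_tL^4_x\ \ (0<\eta<\eta_0),\qquad W_{\eta,s}D\in L^1_tL^2_x\ \ (0<\eta<\eta_1).
\]
Then for $0<\eta<\eta_1$ and $s\in I$,
\[
\|W_{\eta,s}\ep\|_{L^\infty_tL^2_x}\les\|W_{\eta,s}D\|_{L^1_tL^2_x}.
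\]
If in addition $W_{\eta,s}D\in L^1_{t,x}$, then $\iint De^{-i\zeta x_1+i\zeta^2t}dx\,dt=0$ for $\zeta=s/2+i\eta$.
\end{lemma}

\begin{proof}
Let $g$ belong to the Hermite basis of $L^2(\R^2)$. Pair $\ep$ and $D$, in the variables $(x_2,x_3)$, with the free wave $e^{it\Delta}g$. This gives functions $\ep_g,D_g$ of $(t,x_1)$ with $(i\partial_t+\partial_1^2)\ep_g=-D_g$. The $L^{4/3}$ norm of the free wave grows at most polynomially.

We use the extra factor $e^{\delta(|t|+|x_1|)}$ that is available on open sets of weights. For $0<\im\zeta<\min(\eta_0,\eta_1)$, the Fourier transform $\hat\ep_g(t,\zeta)$ in $x_1$ is holomorphic, and
\[
\partial_t(e^{it\zeta^2}\hat\ep_g)=ie^{it\zeta^2}\hat D_g .
\]
The function $e^{it\zeta^2}\hat\ep_g$ tends to zero as $t\to-\infty$ if $2\re\zeta<\sup I$, and as $t\to+\infty$ if $2\re\zeta>\inf I$. In these two ranges, respectively,
\[
\hat\ep_g(t,\zeta)=i\int_{-\infty}^te^{-i(t-t')\zeta^2}\hat D_g\,dt',\qquad
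\hat\ep_g(t,\zeta)=-i\int_t^\infty e^{-i(t-t')\zeta^2}\hat D_g\,dt' .
\]
Both right sides are holomorphic for $0<\im\zeta<\eta_1$ in their ranges. By the identity theorem they agree on the overlap, so together they extend $\hat\ep_g(t,\cdot)$ to this strip.

On the line $\im\zeta=\eta$, use the first formula for $2\re\zeta<s$ and the second for $2\re\zeta>s$. In both cases $|e^{-i(t-t')\zeta^2}|\le e^{\eta s(t-t')}$. The theorems of Plancherel and Paley--Wiener give
\[
\|W_{\eta,s}\ep_g(t)\|_2\les\int\|W_{\eta,s}D_g(t')\|_2\,dt' .
\]
Taking the $\ell^2$ norm in $g$ and using Minkowski's inequality proves the estimate.

Finally, the agreement of the two formulas says that
\[
\xi'\mapsto\iint De^{-i\zeta x_1-i\xi'\cdot(x_2,x_3)+i(\zeta^2+|\xi'|^2)t}\,dx\,dt
\]
is orthogonal to every $\hat g$. If $W_{\eta,s}D\in L^1_{t,x}$, this function is bounded and continuous. It therefore vanishes identically, and in particular at $\xi'=0$.
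\end{proof}

\end{document}
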